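\documentclass[12pt,leqno]{amsart}
\usepackage{amscd,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Aff}{\mathbb A}
\newcommand{\hA}{\widehat{\mathbb A}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}

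\begin{document}

\title{Relative Rigid Cohomology and Compact Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Berthelot's conjecture that the relative rigid cohomology of a proper smooth family, with coefficients in an overconvergent ($F$-)isocrystal, is an overconvergent ($F$-)isocrystal. The base is an arbitrary pair over a perfect field. We compute the cohomology on two nested systems of affinoids and deduce its finiteness from the compactness of the restriction map between them.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a complete discrete valuation ring $V$ of mixed characteristic, with fraction field $K$ and perfect residue field $k$ of characteristic $p$. Overconvergent isocrystals play the role of local systems in rigid cohomology, and Berthelot \cite[(4.3)]{Be1} predicted that the cohomology of a proper smooth family is such an object. In this paper we derive this from the foundations of rigid cohomology by an argument of Cartan--Serre type.

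We first fix some terms. A \emph{pair} $(Z,\ol Z)$ is an open immersion of separated $k$-schemes of finite type. A \emph{triple} $T=(Z,\ol Z,\cZ)$ adds a closed immersion of $\ol Z$ into a separated $p$-adic formal $V$-scheme of finite type. Let
\[
f:(X,\ol X)\lra (Y,\ol Y)
\]
be a morphism of pairs with $\ol X\to\ol Y$ proper, $X=f^{-1}(Y)$ and $X\to Y$ smooth. Let $\cE$ be an overconvergent isocrystal on $(X,\ol X)/K$. For a triple $T$ over $(Y,\ol Y)$, let $(X_T,\ol X_T)$ be the pull-back of $(X,\ol X)$ to $(Z,\ol Z)$. We write
\[
R^qf_{T*}\cE:=R^qf_{(X_T,\ol X_T)/\cZ,\mathrm{rig}*}\,\cE
\]
for its relative rigid cohomology, which is a $j^\dagger\cO_{\tube{\ol Z}_\cZ}$-module. Put $T(1)=(Z,\ol Z,\cZ\times_V\cZ)$, with projections $p_1,p_2:T(1)\to T$. Over $\Spf V$, Shiho's formulation \cite[Conjecture 0.1]{Sh} of the conjecture is the following.

\begin{conj}\label{conj}
For each $q\ge0$ there is a unique overconvergent isocrystal $\cF$ on $(Y,\ol Y)/K$ with this property: on every triple $T$ over $(Y,\ol Y)$ with $\cZ$ smooth over $V$ around $Z$, it is realized, functorially in $T$, by $R^qf_{T*}\cE$ with the stratification
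\begin{equation}\label{strat}
p_2^*R^qf_{T*}\cE\xrightarrow{\ \sim\ }R^qf_{T(1)*}\cE
\xleftarrow{\ \sim\ }p_1^*R^qf_{T*}\cE .
\end{equation}
A Frobenius structure on $\cE$ induces one on $\cF$.
\end{conj}

The main results of \cite{Sh}, Theorems 0.3 and 0.4 there, prove the weaker form in which $T$ runs over a suitable subcategory of triples. They assume either that $Y$ is smooth or that $\cE$ has a Frobenius structure. The next two theorems, proved in Section 4, give Conjecture \ref{conj} itself and so contain both results.

\begin{thm}\label{main}
For every triple $T$ over $(Y,\ol Y)$, the module $R^qf_{T*}\cE$ is locally free of finite rank. For every morphism $u:T'\to T$ of such triples, the base change map $u^*R^qf_{T*}\cE\to R^qf_{T'*}\cE$ is an isomorphism. These modules form an overconvergent isocrystal $R^qf_*\cE$ on $(Y,\ol Y)/K$, and it is the unique one with the property in Conjecture \ref{conj}.
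\end{thm}

\begin{thm}\label{frob}
Let $F$ be the $p^a$-th power Frobenius, and fix a lift $\sigma$ of it to $V$. Then the natural map $F^*R^qf_*\cE\to R^qf_*F^*\cE$ is an isomorphism. Hence a Frobenius structure on $\cE$ induces one on $R^qf_*\cE$.
\end{thm}

The liftable case of the conjecture is due to Berthelot \cite[Th\'eor\`eme 5]{Be1} and Tsuzuki \cite{Ts}. Shiho's proof uses log crystalline and log convergent cohomology, alterations, proper descent, and Kedlaya's extension and full faithfulness theorems. Variants for arithmetic $\mathcal D$-modules, for the convergent site and for the crystalline site were proved in \cite{Ca}, \cite{Xu} and \cite{DTZ}; see \cite{La} for a survey of the formulations. Ertl and Vezzani \cite{EV} treated constant coefficients by means of motives and solid modules. Qin \cite[Theorem 6.1.1]{Q} recently treated arbitrary overconvergent isocrystals on schemes, which is the case of proper $\ol Y$. His proof constructs an analytic stack attached to a scheme and uses its six functor formalism. He also reports an independent proof by D'Addezio using edged crystalline cohomology, which we have not seen.

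What is new here is therefore mainly the proof. Apart from standard facts on affinoids, Banach spaces and isocrystals, it uses Chow's lemma, the strong fibration theorem and the Poincar\'e lemma. These are the results already needed to define rigid cohomology. No finiteness theorem for any cohomology theory is assumed. We do not treat the supplementary results of \cite{Sh} on non-smooth morphisms or on formal bases other than $\Spf V$.

The proof goes as follows. Embed the members of an affine covering of $\ol X_T$ in affine spaces, with coordinates $x$ and equations $e$, and consider the \v Cech--de Rham complex of the affinoids $\{|x|\le\rho,\ |e|\le\lambda\}$. In Section 1 we prove two invariance statements. In the limit over strict neighborhoods, properness allows us to move $\rho$ beyond $1$, and smoothness allows us to change $\lambda$. Decreasing both $\rho$ and $\lambda$ gives a compact map. Section 2 contains a finiteness criterion for this situation over an overconvergent base. In Section 3 we apply it, and we check base change on fibers. In Section 4 we deduce the two theorems.

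Several of the ideas are borrowed. Finiteness by compactness comes from Cartan--Serre \cite{CS} and, in rigid geometry, from Kiehl \cite{Ki}; Lemma \ref{schwartz} is a form of the theorem of L.~Schwartz used there. Tubes of radius $\lambda$ are central in \cite{Sh}. Our Proposition \ref{radius} is a variant of \cite[Theorem 4.16]{Sh}, and of Berthelot's comparison with Monsky--Washnitzer cohomology \cite{Be3}. Lemma \ref{baire} uses the argument of Grothendieck's factorization theorem. Proposition \ref{criterion} is modeled on the principle of Clausen and Scholze that compact nuclear objects are dualizable \cite{ClS}. Checking base change on fibers follows Tsuzuki \cite{Ts}. The use of roots of unity in Section 4 is classical in Monsky--Washnitzer theory (see \cite{vdP}). We prove each of these steps in the form needed.

\section*{Convention}

\noindent(1) We keep $f$ and $\cE$ as above. Let $\pi$ be a uniformizer of $V$. All radii lie in $|\pi|^{\mathbb Q}$, and $\rho_n:=|\pi|^{-1/n}$, a sequence decreasing to $1$. A morphism of triples $(U,\ol U,\cP)\to(Z,\ol Z,\cZ)$ is called smooth (resp.\ \'etale) if $\cP\to\cZ$ is so around $U$. We write $D(g)$ for the open locus where a function $g$ is invertible.

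\smallskip
\noindent(2) We view rigid spaces as adic spaces, which does not change their sheaves. Let $Q=(U,\ol U,\cP)$ be a triple. For $x\in\cP_K$ let $x^\circ$ be its rank one generization, and put
$\tube U_\cP=\{x\mid \mathrm{sp}(x^\circ)\in U\}$.
This is a closed subset of the usual open tube $\tube{\ol U}_\cP$, and $j^\dagger$ is restriction to this subset followed by direct image \cite[\S1]{AL}. So we identify $j^\dagger\cO$-modules with modules over $\cO_Q:=\cO_{\cP_K}|_{\tube U_\cP}$. Coherent $\cO_Q$-modules, their morphisms and their connections extend to an open neighborhood of $\tube U_\cP$, uniquely up to shrinking it \cite[2.1.10, 2.2.3]{Be2}.

\smallskip
\noindent(3) An overconvergent isocrystal $\cE$ on a pair consists of a coherent $\cO_Q$-module $\cE_Q$ for each triple $Q$ over the pair, with transitive isomorphisms $u^*\cE_Q\cong\cE_{Q'}$ for morphisms $u:Q'\to Q$. If the pair itself underlies a triple $Q$ smooth over $V$, this is equivalent to a coherent $\cO_Q$-module with a stratification on $Q(1)$. All the $\cE_Q$ are locally free, since a coherent module with integrable connection on a smooth rigid space over $K$ is locally free. See \cite[\S2]{Be2} and \cite[Chapter 7]{LS}.

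\smallskip
\noindent(4) Let $G_1\supseteq G_2\supseteq\cdots$ be affinoid opens with intersection $G$. Every open neighborhood of $G$ contains some $G_n$, by compactness of the constructible topology. For a coherent module $\mathcal G$ on such a neighborhood,
\[
R\Gamma(G,\mathcal G|_G)=\varinjlim_n\Gamma(G_n,\mathcal G).
\]
This follows from the acyclicity of affinoids and the continuity of cohomology of spectral spaces \cite[Tag 0A37]{St}.

\section{Atlases and tubes of radius $\lambda$}

In this section we recall how relative rigid cohomology is computed and prove the two invariance statements. Fix a triple $T=(Z,\ol Z,\cZ)$ over $(Y,\ol Y)$.

\begin{defn}
A \emph{chart} is a triple $Q=(U,\ol U,\cP)$ smooth over $T$, with a morphism $(U,\ol U)\to(X_T,\ol X_T)$ over $(Z,\ol Z)$ such that $U\to X_T$ is an open immersion. The product of two charts is
\[
Q\times Q'=(U\cap U',\ \ol U\times_{\ol X_T}\ol U{}',\ \cP\times_\cZ\cP').
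\]
Consider a finite ordered family of charts $Q_i=(U_i,\ol U_i,\cP_i)$. It is an \emph{open atlas} if the $\ol U_i$ form an open covering of $\ol X_T$ and $U_i=X_T\cap\ol U_i$. It is a \emph{proper atlas} if the $U_i$ cover $X_T$ and each $\ol U_i\to\ol X_T$ is proper. For a non-empty set $I$ of indices we put $Q_I=(U_I,\ol U_I,\cP_I)=\prod_{i\in I}Q_i$.
\end{defn}

For a chart $Q$, let $\DR(Q)$ be the de Rham complex of $\cE_Q$ relative to $\cZ_K$. It is a complex of sheaves on $\tube U_\cP$. We use the following foundational result of Berthelot.

\begin{thm}\label{berthelot}
Let $u:Q'=(U,\ol U{}',\cP')\to Q=(U,\ol U,\cP)$ be a morphism of charts which is the identity on $U$, with $\ol U{}'\to\ol U$ proper.
\begin{enumerate}
\item {\rm(Strong fibration theorem; \cite[1.3.5]{Be2}, \cite[\S3.4]{LS}.)} If $u$ is \'etale, it identifies $\tube U_{\cP'}$ with $\tube U_\cP$ and is an isomorphism between open neighborhoods of these sets.
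\item {\rm(Poincar\'e lemma; \cite[\S6.5]{LS}.)} If $u$ is smooth, then $\DR(Q)\to Ru_*\DR(Q')$ is a quasi-isomorphism.
\end{enumerate}
\end{thm}

Take an open atlas, with projections $\pr_I:\tube{U_I}_{\cP_I}\to\tube Z_\cZ$. Let $M_T$ be the total complex of the ordered \v Cech diagram $I\mapsto R\pr_{I*}\DR(Q_I)$. Here and below, derived functors are computed with Godement resolutions, so they are functorial on complexes. Then
\[
R^qf_{T*}\cE=\cH^q(M_T),
\]
and in the derived category $M_T$ is independent of the atlas and functorial in all the data \cite[\S10]{CT}. (The definition there uses the full \v Cech nerve. By Theorem \ref{berthelot}(2), the comparison on $E_1$-terms is the usual quasi-isomorphism between the full and the ordered \v Cech complexes of a presheaf.) Pulling back an atlas along $u:T'\to T$ gives the base change map $Lu^*M_T\to M_{T'}$, which is transitive in $u$.

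Put $\Gamma(Q)=R\Gamma(\tube U_\cP,\DR(Q))$. For an atlas, let $\Gamma(Q_\bullet)$ be the total complex of $I\mapsto\Gamma(Q_I)$. For an open atlas it represents
\[
M(T):=R\Gamma(\tube Z_\cZ,M_T).
\]

\begin{prop}\label{atlas}
Let $(Q_i)$ be an open atlas and $(\wt Q_i)$ a proper atlas, with morphisms of charts $Q_i\to\wt Q_i$. Then $\Gamma(\wt Q_\bullet)\to\Gamma(Q_\bullet)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Let $Q'=(U',\ol U{}',\cP')$ be any chart. We claim that the maps from $\Gamma(Q')$ to $\Gamma(Q'\times\wt Q_\bullet)$ and to $\Gamma(Q'\times Q_\bullet)$ are quasi-isomorphisms.

Let $\wt U_I\subseteq X_T$ be the first component of $\wt Q_I$. Theorem \ref{berthelot}(2) identifies $\Gamma(Q'\times\wt Q_I)$ with $\Gamma(U'\cap\wt U_I,\ol U{}',\cP')$. So the first map is \v Cech descent for the finite closed covering of $\tube{U'}_{\cP'}$ by the tubes of the $U'\cap\wt U_i$.

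For the second map, let $\cP'_I\subseteq\cP'$ be the open subset obtained by removing the points of $\ol U{}'$ that do not map to $\ol U_I$. Replacing $\cP'$ by $\cP'_I$ in $Q'\times Q_I$ does not change its tubes. So Theorem \ref{berthelot}(2) identifies $\Gamma(Q'\times Q_I)$ with $\Gamma(Q'|_{\cP'_I})$, and the second map is \v Cech descent for an open covering. This proves the claim.

Now consider the commutative diagram
\[
\begin{CD}
\Gamma(\wt Q_\bullet)@>{p_1^*}>>\Gamma(\wt Q_\bullet\times Q_\bullet)@<{p_2^*}<<\Gamma(Q_\bullet)\\
@VVV@VVV@|\\
\Gamma(Q_\bullet)@>{p_1^*}>>\Gamma(Q_\bullet\times Q_\bullet)@<{p_2^*}<<\Gamma(Q_\bullet),
\end{CD}
\]
whose middle terms are totalized over two independent indices. By the claim all horizontal arrows are quasi-isomorphisms. Hence so are the vertical ones.
\end{proof}

\begin{defn}
The triple $T$ is \emph{small} if $\cZ=\Spf A$, $\ol Z=\Spec A/\fa$ for an ideal of definition $\fa$, and $Z=D(g)$ for some $g\in A$. A radius $\lambda<1$ is then \emph{admissible} if the spectral norm of every element of $\fa$ is at most $\lambda$. All $\lambda$ close to $1$ are admissible.

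For a chart $(U,\ol U,\cP)$, the \emph{tube of radius $\lambda$} is the set $[U]_{\cP,\lambda}$ of those $x\in\tube U_\cP$ such that $|e(x^\circ)|\le\lambda$ for all $e$ in the ideal of $\ol U$ at $\mathrm{sp}(x^\circ)$. It suffices to test generators of this ideal. We put $\Gamma_\lambda(Q)=R\Gamma([U]_{\cP,\lambda},\DR(Q))$.
\end{defn}

The next proposition is the only step of the proof of Theorem \ref{main} that uses the smoothness of $X\to Y$.

\begin{prop}\label{radius}
If $T$ is small and $\lambda$ is admissible, then $\Gamma(Q)\to\Gamma_\lambda(Q)$ is a quasi-isomorphism for every chart $Q=(U,\ol U,\cP)$.
\end{prop}

\begin{proof}
A finite open covering of $\cP$ gives open coverings of both tubes. A finite open covering of $U$, with $\ol U$ and $\cP$ unchanged, gives closed coverings of both. So the assertion is local on $\cP$ and on $U$. Since $U$ is smooth over $Z$, the Jacobian criterion lets us assume the following. The formal scheme $\cP$ is affine, and $U=\ol U\cap D(h)$. There are functions $t_1,\dots,t_d,e_1,\dots,e_r$ on $\cP$, with each $e_j$ zero on $\ol U$. On $D(h)$, the map $(t,e):\cP\to\hA^{d+r}_\cZ$ is \'etale and the ideal of $U$ is generated by $\fa$ and the $e_j$.

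Let $\cU\subseteq\cP$ be the zero locus of the $e_j$. The map $t:\cU\to\hA^d_\cZ$ is \'etale on $D(h)$, so $Q_0=(U,\ol U,\cU)$ is a chart. Put
\[
\cP'=\cU\times_\cZ\hA^r_\cZ,\qquad \cP''=\cP\times_{\hA^{d+r}_\cZ}\cP',
\]
where $\cP'$ maps to $\hA^{d+r}_\cZ$ by $t\times\mathrm{id}$. Embed $\ol U$ in $\cP'$ by the zero section, and in $\cP''$ diagonally. Both projections from $\cP''$ are \'etale around $U$. By Theorem \ref{berthelot}(1) they identify the three tubes of $U$ and their de Rham complexes. They also identify the tubes of radius $\lambda$. Indeed, a section of an \'etale map is an open immersion, so near $U$ the ideal of $U$ in $\cP''$ is generated by its ideal in either factor. We may therefore replace $\cP$ by $\cP'$.

Now $\Gamma(Q_0)\to\Gamma(Q)$ is a quasi-isomorphism by Theorem \ref{berthelot}(2), and it remains to treat $\Gamma(Q_0)\to\Gamma_\lambda(Q)$. Put $G_n=\{|h|\ge\rho_n^{-1}\}\subseteq\cU_K$, and let $\mathbb B_n$ be the closed $r$-dimensional polydisc of radius $\rho_n\lambda$. As $\fa$ is an ideal of definition and $\lambda$ is admissible,
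\[
\tube U_\cU=\bigcap_nG_n,\qquad [U]_{\cP',\lambda}=\bigcap_n\,G_n\times\mathbb B_n .
\]
By Convention (4), both complexes are colimits of complexes of sections. The module with connection on $G_n\times\mathbb B_n$ is pulled back from $G_n$. Termwise integration on $\mathbb B_n$ gives a formal homotopy between the identity and the projection onto forms pulled back from $G_n$. It divides terms of degree $\nu$ by $\nu$, and $|1/\nu|$ grows at most polynomially. So it converges on the smaller polydisc $\mathbb B_{n+1}$ and defines a homotopy on the colimit.
\end{proof}

\section{Preliminaries on Banach modules}

In this section we prove the finiteness criterion, Proposition \ref{criterion}. Let $R$ be a $K$-affinoid algebra with a residue norm. Its unit ball $R_{\le1}$ is noetherian. We norm Banach $R$-modules $N$ so that the balls $N_{\le r}$ are $R_{\le1}$-modules. Maps between Banach modules are continuous and linear.

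We use the open mapping theorem in this form: a map of Banach spaces with non-meager image is surjective and open. In particular, bounded families and null families lift along surjections.

Let $c_0(\Sigma,N)$ be the module of null families in $N$ indexed by a set $\Sigma$. The functor $c_0(\Sigma,-)$ preserves exact complexes of Banach modules. We call $c_0(\Sigma,R)$ \emph{free}. Maps from it correspond to bounded families, so they lift along surjections, and every Banach module is a quotient of a free one. By the usual construction of projective resolutions, every bounded complex of Banach modules receives a quasi-isomorphism from a bounded above complex of free ones.

A map $N\to N'$ is \emph{compact} if, for all $r,\delta>0$, the image of $N_{\le r}$ in $N'/N'_{\le\delta}$ is a finitely generated $R_{\le1}$-module. Since $R_{\le1}$ is noetherian, it is enough that this image lie in a finitely generated module. Composing a compact map with any map, on either side, gives a compact map.

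\begin{lem}\label{schwartz}
Let $(N,d)$ be an exact complex of Banach $R$-modules. Let $d'=d+\kappa$ be another differential on $N$, with $\kappa$ compact in each degree. Then each $H^q(N,d')$ is a finitely generated $R$-module.
\end{lem}

\begin{proof}
Choose $c\ge1$ such that every $d$-cocycle $v$ of degree $q$ or $q+1$ has a $d$-primitive of norm at most $c\|v\|$. Let $S\subseteq N^q$ be the kernel of $d'$, and put
\[
S'=\{z\in S_{\le1}\mid \|\kappa z\|\le|\pi|/c\},\qquad
S''=S\cap\bigl(N^q_{\le|\pi|}+\kappa N^{q-1}_{\le c}\bigr).
\]
Since $\kappa$ is compact and $R_{\le1}$ is noetherian, $S_{\le1}/S'$ and $S''/\pi S_{\le1}$ are finitely generated over $R_{\le1}$.

Let $z\in S'$. As $dz=-\kappa z$, there is $z'$ with $dz'=dz$ and $\|z'\|\le|\pi|$. Then $z-z'=dw$ with $\|w\|\le c$, and so $z-d'w=z'-\kappa w\in S''$. It follows that there are $z_1,\dots,z_s\in S$ with
\[
S_{\le1}\subseteq\sum_jR_{\le1}z_j+d'N^{q-1}_{\le c}+\pi S_{\le1}.
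\]
Iterating this inclusion and summing the resulting series gives $S=\sum_jRz_j+d'N^{q-1}$.
\end{proof}

Now let $g\in R$ be power-bounded. Put
\[
R_n=R\langle y\rangle/(g^ny-\pi),\qquad R_\infty=\varinjlim_nR_n ,
\]
so $R_n$ is the algebra of the affinoid $W_n=\{|g|\ge\rho_n^{-1}\}$. For a Banach $R_m$-module $N$ and $n\ge m$, put
\[
N_{[n]}=N\langle y\rangle/(g^ny-\pi)N\langle y\rangle .
\]
This is an algebraic quotient: we do not take the closure of the submodule. We have $(R_m)_{[n]}=R_n$, and hence $c_0(\Sigma,R_m)_{[n]}=c_0(\Sigma,R_n)$.

\begin{lem}\label{localize}
The functor $N\mapsto N_{[n]}$ preserves quasi-isomorphisms between complexes of Banach $R_m$-modules.
\end{lem}

\begin{proof}
Let $N$ be the cone, which is exact. Then $N\langle y\rangle=c_0(\mathbb N,N)$ is exact. Multiplication by $g^ny-\pi$ is injective on it, as one sees from the lowest non-zero coefficient of a series. So its cokernel $N_{[n]}$ is exact.
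\end{proof}

A \emph{tower} is a sequence $(N_n)_{n\ge n_0}$ of complexes of Banach $R_n$-modules, concentrated in a fixed finite range of degrees, with $R_n$-linear maps $N_n\to N_{n+1}$. We put $N_\infty=\varinjlim N_n$.

\begin{lem}\label{baire}
Let $N$ be a tower with $N_\infty$ exact. Let $\psi:P\to N_{n_0}$ be a map from a complex of free Banach $R_{n_0}$-modules. Then $P\to N_m$ is null-homotopic for some $m$.
\end{lem}

\begin{proof}
Fix $n$ and $i$, and let $S\subseteq N^i_n$ be the module of cocycles. For $m\ge n$ consider the Banach $R_n$-module
\[
S_m=\{(z,w)\in S\times N_m^{i-1}\mid z=dw\text{ in }N^i_m\}.
\]
The images of the projections $S_m\to S$ cover $S$. By Baire's theorem one of them is non-meager, so that projection is surjective. Hence any map from a free module to $S$ can be written in $N_m^i$ as $d$ composed with a map to $N_m^{i-1}$.

Now construct a homotopy $H$ by descending induction, starting with zero in high degrees. The map $\psi^i-H^{i+1}d$ takes values in cocycles, so after increasing $n$ it has the form $dH^i$. The tower is bounded, so only finitely many increases are needed.
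\end{proof}

Recall that a complex is \emph{pseudo-coherent} if it is quasi-isomorphic to a bounded above complex of finite free modules. This property passes to direct summands in the derived category. A pseudo-coherent complex of finite Tor-dimension is perfect \cite[Tags 064X, 0658]{St}.

\begin{prop}\label{criterion}
Let $C^+\xrightarrow{\alpha}C\xrightarrow{\beta}C^-$ be maps of towers such that:
\begin{enumerate}
\item the natural maps $(C_m)_{[n]}\to C_n$ are bijective for $n\ge m\ge n_0$;
\item each $\alpha_n$ is compact over $R_n$ in each degree;
\item $\beta\alpha:C^+_\infty\to C^-_\infty$ is a quasi-isomorphism.
\end{enumerate}
Then $C^-_\infty$ is a pseudo-coherent complex of $R_\infty$-modules.
\end{prop}

\begin{proof}
Choose a quasi-isomorphism $\theta:P\to C_{n_0}$ from a bounded above complex of free Banach modules. Apply Lemma \ref{baire} to the tower $N=\mathrm{Cone}(\beta\alpha)$ and the map $(\beta\theta,0):P\to N_{n_0}$. The two components of the null-homotopy are a map of complexes $s:P\to C^+_m$ and a homotopy $H$ with values in $C^-_m$ such that
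\begin{equation}\label{homotopy}
\beta(\theta-\alpha s)=dH+Hd .
\end{equation}
For $n\ge m$, the maps $\theta,s,H$ extend uniquely to the complex $P_n=P_{[n]}$ of free Banach $R_n$-modules, and \eqref{homotopy} still holds. Put
\[
J_n=\mathrm{Cone}(\theta-\alpha s:P_n\to C_n).
\]

The cone of $\theta:P_m\to C_m$ is exact, by (1) and Lemma \ref{localize}. By (2), its differential differs from that of $J_m$ by a compact map. So $J_m$ has finitely generated cohomology, by Lemma \ref{schwartz}. As $R_m$ is noetherian, there is a quasi-isomorphism $L\to J_m$ from a bounded above complex of finite free $R_m$-modules. Since $J_n=(J_m)_{[n]}$, Lemma \ref{localize} shows that $L\otimes_{R_m}R_n\to J_n$ is a quasi-isomorphism for all $n\ge m$. Hence $J_\infty=\varinjlim J_n$ is pseudo-coherent over $R_\infty$.

By \eqref{homotopy}, the map $\beta:C_\infty\to C^-_\infty$ factors through $J_\infty$. So the quasi-isomorphism $\beta\alpha$ factors through $J_\infty$. Therefore $C^-_\infty$ is a direct summand of $J_\infty$ in the derived category.
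\end{proof}

\section{Relative rigid cohomology (I): finiteness and base change}

In this section we prove that $M_T$ is perfect and commutes with base change. We begin with a small triple $T=(D(g),\Spec A/\fa,\Spf A)$ and use the notation of Section 2 for $R=A\otimes_VK$. Then $\tube Z_\cZ=\bigcap_nW_n$, and
\[
R_T:=\Gamma(\tube Z_\cZ,\cO_T)=R_\infty .
\]
A classical point of $\tube Z_\cZ$ has a residue field $K'$ finite over $K$. Let $V'$ be the ring of integers of $K'$ and $k'$ its residue field. The point defines a morphism of small triples $t=(\Spec k',\Spec k',\Spf V')\to T$ with $R_t=K'$. We call $t$ a \emph{point} of $T$.

The properness of $\ol X\to\ol Y$ enters through the following lemma.

\begin{lem}\label{chow}
There are finitely many closed subschemes $\wt X_i\subseteq\mathbb P^{N_i}_{\ol Z}$, with $\ol Z$-morphisms $\wt X_i\to\ol X_T$, such that the maps $\ol U_i:=\wt X_i\cap\Aff^{N_i}_{\ol Z}\to\ol X_T$ are open immersions and cover $\ol X_T$.
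\end{lem}

\begin{proof}
Let $O$ be an affine open neighborhood of a point $x\in\ol X_T$. By the precise form of Chow's lemma \cite[I, 5.7.14]{RG}, there are a projective $\ol Z$-scheme $\wt X$ and a morphism $\wt X\to\ol X_T$ which is an isomorphism over $O$. Choose a homogeneous form $\ell$ of positive degree whose non-vanishing locus in $\wt X$ contains $x$ and lies in $O$. Re-embed $\wt X$ by $\ell$ and all monomials of the same degree. This locus then becomes the intersection of $\wt X$ with the standard affine space. Finitely many such loci cover $\ol X_T$.
\end{proof}

\begin{prop}\label{perfect}
Let $T$ be small. Then $M(T)$ is a perfect complex of $R_T$-modules. For every point $t$ of $T$, the map $M(T)\otimes^L_{R_T}R_t\to M(t)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
With the notation of Lemma \ref{chow}, put $U_i=X_T\cap\ol U_i$ and
\[
Q_i=(U_i,\ol U_i,\hA^{N_i}_\cZ)\lra
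\wt Q_i=(U_i,\wt X_i,\widehat{\mathbb P}^{N_i}_\cZ).
\]
These form an open atlas and a proper atlas. Let $\cP_I\subseteq\wt\cP_I$ be the formal schemes of $Q_I$ and $\wt Q_I$. Then $\cP_I=\hA^{N_I}_\cZ$ with $N_I=\sum_{i\in I}N_i$; call its coordinates $x$. Choose finite sets $\Phi_I\subseteq A[x]$ defining $\ol U_I$ in $\Aff^{N_I}_{\ol Z}$, with $\Phi_{I'}\subseteq\Phi_I$ for $I'\subseteq I$. Consider the affinoids
\[
G_I(n;\rho,\eta)=\{|x|\le\rho,\ |e|\le\eta\ \ (e\in\Phi_I)\}
\subseteq W_n\times\Aff_K^{N_I,\mathrm{an}} .
\]
They are compatible with the projections for $I'\subseteq I$. Fix admissible radii $\lambda<\mu<1$. Since $U_I=\ol U_I\cap D(g)$, we have
\begin{equation}\label{tubes}
\begin{split}
[U_I]_{\wt\cP_I,\mu}&=\bigcap_nG_I(n;\rho_n,\rho_n\mu),\\
[U_I]_{\cP_I,\lambda}&=\bigcap_nG_I(n;1,\rho_n\lambda).
\end{split}
\end{equation}

The $\cE_{\wt Q_I}$ form a finite diagram of locally free modules with integrable connection. By Convention (2) and (4), this diagram extends to the affinoids $G_I(n_0;\rho_{n_0},\rho_{n_0}\mu)$ for some $n_0$. We may assume $\rho_{n_0}\lambda\le\mu$. Let $\Omega(n;\rho,\eta)$ be the total complex of the \v Cech diagram of de Rham complexes of sections over the $G_I(n;\rho,\eta)$. For $n\ge n_0$ put
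\[
C^+_n=\Omega(n;\rho_n,\rho_n\mu),\qquad
C_n=\Omega(n;1,\mu),\qquad
C^-_n=\Omega(n;1,\rho_n\lambda).
\]
Restriction gives maps of towers $C^+\xrightarrow{\alpha}C\xrightarrow{\beta}C^-$. We check the conditions of Proposition \ref{criterion}.

(1) The affinoid $G_I(n;1,\mu)$ is the rational subdomain $\{|g^n|\ge|\pi|\}$ of $G_I(m;1,\mu)$. So a coherent module with sections $N$ on the latter has sections $N_{[n]}$ on the former.

(2) The algebra of $G_I(n;\rho,\eta)$ is the quotient of $R_n\langle x/\rho,z/\eta\rangle$ by the relations $z_e=e$ for $e\in\Phi_I$. The map
\[
R_n\langle x/\rho_n,\,z/(\rho_n\mu)\rangle\lra R_n\langle x,\,z/\mu\rangle
\]
multiplies the norm of the homogeneous part of degree $\nu$ by $\rho_n^{-\nu}$, so it is compact. In each degree, $\alpha_n$ is induced on quotients by a finite direct sum of such maps. Bounded sets lift along surjections, so $\alpha_n$ is compact.

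(3) There is a commutative diagram of complexes of $R_T$-modules
\[
\begin{CD}
\Gamma(\wt Q_\bullet)@>>>\Gamma_\mu(\wt Q_\bullet)@<<<C^+_\infty\\
@VVV@VVV@VV{\beta\alpha}V\\
\Gamma(Q_\bullet)@>>>\Gamma_\lambda(Q_\bullet)@<<<C^-_\infty .
\end{CD}
\]
The horizontal arrows on the left are quasi-isomorphisms by Proposition \ref{radius}. Those on the right are quasi-isomorphisms by \eqref{tubes} and Convention (4). The left vertical arrow is one by Proposition \ref{atlas}. Hence so is $\beta\alpha$.

Thus $M(T)\simeq C^-_\infty$ is pseudo-coherent. The $G_I$ are open in affine spaces over $W_n$ and the coefficients are locally free, so the terms of $C^-_n$ are flat over $R_n$. Hence $C^-_\infty$ is a bounded complex of flat $R_T$-modules, and $M(T)$ is perfect.

Given a point $t$, choose $\lambda$ admissible for both $T$ and $t$, and pull back the atlases and the $\Phi_I$ to $t$. The affinoids for $t$ are the fibers of those for $T$. So the complex $C^-_n$ for $t$ is $C^-_n\otimes_{R_n}R_t$. Passing to the colimit and using flatness gives the last assertion.
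\end{proof}

\begin{lem}\label{points}
Let $T$ be small. A map of perfect complexes over $R_T$ is a quasi-isomorphism if it becomes one after $\otimes^L_{R_T}R_t$ for every point $t$ of $T$.
\end{lem}

\begin{proof}
Suppose the cone is not exact. Its top non-zero cohomology module is finitely presented, so it equals $N\otimes_{R_m}R_T$ for a finite $R_m$-module $N$. Its fibers at all points of $T$ vanish. So $|g|<1$ at every classical point of the support of $N$. By the maximum principle this support misses $W_n$ for large $n$. Then $N\otimes_{R_m}R_T=0$, a contradiction.
\end{proof}

\begin{thm}\label{derived}
For every triple $T$ over $(Y,\ol Y)$, the complex $M_T$ is perfect over $\cO_T$. For every morphism $u:T'\to T$ of such triples, $Lu^*M_T\to M_{T'}$ is a quasi-isomorphism.
\end{thm}

\begin{proof}
We first reduce to small triples. We may assume $\cZ=\Spf A$. Let $W\subseteq\tube{\ol Z}_\cZ$ be an affinoid open. Choose a topologically finitely generated ring of definition $A'\subseteq\cO(W)$ containing the image of $A$. We are free to enlarge $A'$ by finitely many power-bounded elements. Let $T_W$ be the pull-back of $T$ to $\Spf A'$. The tubes of a pulled-back atlas are the inverse images of $W$ in the original tubes, so
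\begin{equation}\label{restrict}
M_{T_W}=M_T|_{W\cap\tube Z_\cZ}.
\end{equation}

By the maximum principle, the ideal of $\ol Z$ generates an ideal of definition of $A'$. Write $Z=\ol Z\cap\bigcup_{i=0}^cD(g_i)$ with $g_0=\pi$. The rational domains $\{|g_j|\le|g_i|\text{ for all }j\}$ cover $\cZ_K$. If $W$ lies in the $i$-th one and $A'$ contains all $g_j/g_i$, then $T_W$ is small with $g=g_i$. Apply the same construction to $T'$ and an affinoid $W'\subseteq u^{-1}(W)$, with a ring of definition containing the image of $A'$. This gives a morphism $T'_{W'}\to T_W$ of small triples. Both assertions are local on the tubes, so we may assume that $T$ and $T'$ are small.

By Proposition \ref{perfect}, the base change map
\begin{equation}\label{bc}
M(T)\otimes^L_{R_T}R_{T'}\lra M(T')
\end{equation}
is a map of perfect complexes. Let $t'$ be a point of $T'$. It lies over a point $t$ of $T$, and $R_{t'}$ is a finite extension of $R_t$. The last paragraph of the proof of Proposition \ref{perfect} applies unchanged to $t'\to T$, since $R_{t'}$ is finite over each $R_n$. So both sides of \eqref{bc} specialize to $M(t')$, compatibly with the map. By Lemma \ref{points}, \eqref{bc} is a quasi-isomorphism.

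Apply this to $T_W\to T$ for all affinoid opens $W\subseteq\cZ_K$; each such $T_W$ is small. Using \eqref{restrict} and passing to stalks, we find that
\[
M(T)\otimes^L_{R_T}\cO_T\lra M_T
\]
is a quasi-isomorphism. The same holds for $T'$. Both assertions now follow from Proposition \ref{perfect} and \eqref{bc}.
\end{proof}

\section{Relative rigid cohomology (II): overconvergence and Frobenius}

In this section we deduce the theorems of the Introduction from Theorem \ref{derived}.

\begin{proof}[Proof of Theorem \ref{main}]
Choose a finite affine open covering $\ol Y=\bigcup_l\ol Y_l$ and closed immersions $\ol Y_l\hookrightarrow\hA^{m_l}_V$. Put $T_l=(Y\cap\ol Y_l,\ol Y_l,\hA^{m_l}_V)$.

Since $M_{T_l}$ is perfect, $\cH^q(M_{T_l})$ is coherent. The projections $T_l(1)\to T_l$ are flat on tubes, so Theorem \ref{derived} shows that both arrows of \eqref{strat} are isomorphisms for $T_l$. Transitivity of base change, applied to the diagonal and to the triple product, shows that they define a stratification. By Convention (3), $\cH^q(M_{T_l})$ is locally free for every $q$.

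If a bounded complex $M$ has locally free cohomology sheaves, then $\cH^q(Lu^*M)=u^*\cH^q(M)$ for every $u$. Any triple $T$ over $(Y,\ol Y)$ maps, locally on $\cZ$, to some $T_l$: it suffices to lift the coordinates. So by Theorem \ref{derived} all $\cH^q(M_T)$ are locally free. By the same theorem they commute with every base change. They therefore form an overconvergent isocrystal $R^qf_*\cE$. Its stratification on a smooth triple is \eqref{strat} by construction.

Let $\cF$ be another isocrystal with the property in Conjecture \ref{conj}. That property for $T_l$ gives an isomorphism $\cF\cong R^qf_*\cE$ over $\ol Y_l$. Embed $\ol Y_l\cap\ol Y_{l'}$ in $\hA_V^{m_l}\times\hA_V^{m_{l'}}$. Functoriality for the two projections shows that the isomorphisms agree on $\ol Y_l\cap\ol Y_{l'}$. So they glue, which proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frob}]
Since $k$ is perfect, $\sigma$ is an automorphism of $V$. For a triple $T$ over $(Y,\ol Y)$, let $T^\sigma$ be the same triple with its structure maps to $\ol Y$ and $\Spf V$ followed by $F$ and $\sigma$. By definition $(F^*\cF)_T=\cF_{T^\sigma}$ for any isocrystal $\cF$. The scheme $\ol X_{T^\sigma}$ is the Frobenius twist of $\ol X_T$ over $\ol Z$. The relative Frobenius $\phi:\ol X_T\to\ol X_{T^\sigma}$ pulls $\cE$ back to $F^*\cE$. So it induces maps
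\[
\phi^*:M_{T^\sigma}(\cE)\lra M_T(F^*\cE),
\]
compatible with base change, where we now display the coefficients. On cohomology they form the map in the theorem.

We show that $\phi^*$ is a quasi-isomorphism. As in the proof of Theorem \ref{derived}, we may take $T$ small and pass to global sections. By Lemma \ref{points} and base change, we may assume $T=(\Spec k',\Spec k',\Spf V')$. We may also enlarge $V'$ so that it contains the $p^a$-th roots of unity.

The smooth $k'$-scheme $X_T$ is covered by affine opens $U$ that are \'etale over a torus $\mathbb G_m^d$. Their intersections are of the same kind. By the \v Cech spectral sequence, it suffices to prove that the relative Frobenius $\phi:U\to U'$ of such an open induces an isomorphism between the cohomology of the pairs $(U',U')$ and $(U,U)$.

Lift the \'etale map $U'\to\mathbb G_m^d$ to an \'etale map $\cU'\to\widehat{\mathbb G}^d_{m,V'}$. Let $\cU\to\cU'$ be the pull-back of the $p^a$-th power map of $\widehat{\mathbb G}^d_{m,V'}$. Then $\cU$ is smooth over $V'$. The map $\cU\to\cU'$ lifts $\phi$, because the Frobenius square of an \'etale map is Cartesian. On generic fibers it is a finite \'etale Galois covering with group $\Delta=\mu_{p^a}(V')^d$. Since $K$ has characteristic zero, $\phi^*$ therefore identifies
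\[
H^q\bigl(\cU'_K,\DR(U',U',\cU')\bigr)
=H^q\bigl(\cU_K,\DR(U,U,\cU)\bigr)^{\Delta}.
\]

Each $\gamma\in\Delta$ is the identity on $U$, since $p$-power roots of unity reduce to $1$. So $(1,\gamma)$ and $(1,1)$ are both morphisms from $(U,U,\cU)$ to $(U,U,\cU\times_{V'}\cU)$, and both are sections of $p_1$. By Theorem \ref{berthelot}(2), $p_1^*$ is bijective on cohomology, so the two sections induce the same map. Composing with $p_2^*$ shows that $\gamma$ acts trivially on cohomology. Hence $\phi^*$ is bijective.

Finally, an isomorphism $F^*\cE\cong\cE$ gives $F^*R^qf_*\cE\cong R^qf_*F^*\cE\cong R^qf_*\cE$.
\end{proof}

\begin{rem}
The detailed statements of the main results of \cite{Sh}, Theorems 7.6 and 7.10 there, involve an open subset $U_Y\subseteq Y$ and a covering $\wt Y\to\ol Y$ embedded in a smooth formal scheme $\mathcal Y$. They follow by taking $U_Y=Y$, $\wt Y=\coprod_l\ol Y_l$ and $\mathcal Y=\coprod_l\hA^{m_l}_V$, since our uniqueness argument uses only the $T_l$ and their products. A lift of Frobenius on $\cZ$ is a morphism $T^\sigma\to T$, and through it our Frobenius structure becomes the one considered there.
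\end{rem}

\end{document}
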